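\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\z}{\mathbf z}
\newcommand{\bN}{\mathbf N}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Log-gases with mixed charges]{Bulk universality for log-gases with mixed charges at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

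\begin{abstract}
The one-dimensional log-gas with charges $+1$ and $+2$ is exactly solvable at one temperature, where it is a Pfaffian point process. We consider an arbitrary finite set of positive integer charges at an arbitrary temperature. For each choice of fugacities the infinite gas is shown to have exactly one tempered Gibbs state. This state is the scaling limit of the finite gas at every point of the bulk, for every confining potential of class $C^2$, and whether or not the numbers of particles of each species are fixed. In particular the species do not separate at any temperature. The proof exchanges a segment of length $L$ between two independent gases at a cost $o(\log L)$, which is less than the entropy of the position of the segment.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Log-gases with mixed charges}
The eigenvalues of the classical random matrix ensembles are distributed as equal charges that repel through a logarithmic potential \cite{Fo10}. If the particle at $y_i$ instead has charge $q_i$, the Boltzmann factor at inverse temperature $\beta$ is
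\begin{equation}\label{boltz}
\prod_{i<j}|y_i-y_j|^{\beta q_iq_j}.
\end{equation}
For $\beta=1,2,4$ this is also the eigenvalue Jacobian for real symmetric, Hermitian or self dual matrices whose eigenvalues have multiplicities $q_i$.

One mixture has been studied in detail, namely charges $+1$ and $+2$ at $\beta=1$. Forrester solved it on the circle \cite{Fo84}, \cite[\S6.7]{Fo10}. Rider, Sinclair and Xu \cite{RSX} obtained its global behaviour on the line with a Gaussian weight. Shum and Sinclair \cite{SS} computed the bulk limit of the grand canonical gas on the circle, and predicted on the grounds of universality that the same limit occurs on the line. Forrester and Li \cite{FL} found the skew orthogonal polynomials for all the classical weights, and left open the summation of the correlation kernel, which is the usual route to scaling limits. For other charges there are formulas for the partition function at special temperatures \cite{JJK,Si,WW}.

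Behind these works lies a question that does not depend on solvability. Does \eqref{boltz} have a bulk limit for general charges and general $\beta$, and is this limit universal?

\subsection{Universality and Gibbs states}
For a single species the answer is known. The limit is the process $\mathrm{Sine}_\beta$ \cite{KS,VV}, and its universality was proved in \cite{BEY,Sh,BFG,LSY}. It solves the Dobrushin--Lanford--Ruelle equations \cite{DHLM} and is the only minimiser of a free energy \cite{EHL}. Recently it was shown to be the only stationary solution of finite energy \cite{As}, and the assumption of stationarity was removed in \cite{CL}. It is tail trivial \cite{AS}, and is characterised by loop equations (see \cite{BH} for rational $\beta$).

The main tools of this theory are matrix models, convexity of the energy in the ordered positions, and a closed hierarchy of loop equations. For a mixture we know of no comparable matrix model. Convexity holds only once the order of the species is fixed, and the loop equation contains a term that depends on the composition, so that it does not close. There is also a new phenomenon to exclude: the gas might separate into phases of different composition. One dimension offers no general protection against this when the forces have long range \cite{FS}.

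\subsection{Main results}
Fix $\beta>0$ and a finite set $\Q$ of positive integers with greatest common divisor $1$. By rescaling $\beta$, this covers all finite sets of positive charges with rational ratios.

A \emph{configuration} $X$ is a locally finite set of particles $(u_i,q_i)\in\mathbb R\times\Q$ at distinct positions, and $X(\Lambda)$ is the total charge in $\Lambda$. We also list the positions as a nondecreasing sequence $(x_k)$, with $x_{-1}<0\le x_0$, in which $u_i$ is repeated $q_i$ times. The indices $k$ are called \emph{labels}. We call $X$ \emph{tempered} if $x_k=k+O(|k|^{1-\epsilon})$ as $k\to\pm\infty$, for some $\epsilon>0$.

Let $\z=(z_q)_{q\in\Q}$ be positive fugacities and $\Lambda$ a bounded interval. The kernel $\gamma_\Lambda$ replaces the particles in $\Lambda$ by particles at $u_1<\dots<u_m$ in $\Lambda$, of the same total charge, with law proportional to
\begin{equation}\label{kernel}
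\prod_{i<j}|u_i-u_j|^{\beta q_iq_j}\prod_{i}z_{q_i}e^{\beta q_i\Phi_\Lambda(u_i)}\,du_i,
\qquad
\Phi_\Lambda'(u)=\lim_{n\to\infty}\sum_{|k|\le n,\ x_k\notin\Lambda}\frac1{u-x_k}.
\end{equation}
Here $m$ and the charges are summed over. A \emph{Gibbs state} is a probability measure on tempered configurations that is invariant under every $\gamma_\Lambda$.

\begin{theorem}\label{T1}
For every $\beta>0$ and every $\z$ there is exactly one Gibbs state $\cS_{\beta,\z}$. It is translation invariant and tail trivial, and it depends continuously on $\z$.
\end{theorem}

For the finite gas, let $\Sigma$ be a finite union of open intervals. Let $V\in C^2(\Sigma)$ be such that $V(y)-\frac12\log(1+y^2)$ is bounded below, and let $w_q\in C^1(\Sigma)$ be positive with $w_qe^{-\beta q^2V}$ integrable. As in \cite{RSX,FL}, the grand canonical ensemble consists of all systems of particles $y_1<\dots<y_m$ in $\Sigma$ with total charge $N$. Its law is proportional to
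\begin{equation}\label{ens}
\prod_{i<j}|y_i-y_j|^{\beta q_iq_j}\prod_i N^{1-\beta q_i^2/2}\,w_{q_i}(y_i)\,e^{-\beta Nq_iV(y_i)}\,dy_i .
\end{equation}
The powers of $N$ keep all species at positive density. Gaussian, Laguerre and Jacobi weights are allowed. So is the circle, which by stereographic projection corresponds to $V=\frac12\log(1+y^2)$ and $w_q\propto(1+y^2)^{\beta q^2/2-1}$.

The charge distribution $\mu_N=N^{-1}\sum_iq_i\delta_{y_i}$ converges to the equilibrium measure $\mu$ of $V$ (Appendix \ref{app}), which has a continuous density $\rho$ on $\Sigma$ (Section \ref{s21}). The \emph{bulk} is the set where $\rho>0$.

\begin{theorem}\label{T2}
Let $E$ be any point of the bulk. As $N\to\infty$, the configuration $(N\rho(E)(y_i-E),q_i)_i$ converges to $\cS_{\beta,\z(E)}$, where
\begin{equation}\label{fug}
z_q(E)=w_q(E)\,\rho(E)^{\beta q^2/2-1}.
\end{equation}
The convergence holds in total variation on each bounded interval, and all correlation functions converge in $L^1_{\rm loc}$.
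\end{theorem}

Let $\bN=(N_q)$ be the numbers of particles of each species, and let $\varrho_q(\z)$ be the density of particles of charge $q$ in $\cS_{\beta,\z}$. Write $e^\lambda\z=(e^{\lambda_q}z_q)_q$.

\begin{theorem}\label{T3}
Condition \eqref{ens} on $\bN=\bn_N$, where $\bn_N$ has total charge $N$ and $\bn_N/N\to(c_q)$ with all $c_q>0$. There is $\lambda\in\mathbb R^\Q$ such that
\begin{equation}\label{lam}
\int\varrho_q\big(e^\lambda\z(E)\big)\,d\mu(E)=c_q\qquad(q\in\Q),
\end{equation}
and the conclusion of Theorem \ref{T2} holds with $e^\lambda\z(E)$ in place of $\z(E)$.
\end{theorem}

On the circle $\z(E)$ is constant. A gas of any prescribed composition therefore converges to a single tail trivial state, and there is no separation of phases. For $\beta=1,2,4$, Theorem \ref{T3} gives bulk universality for invariant random matrices with prescribed multiplicities. The case $\beta=1$, $\Q=\{1,2\}$ of Theorem \ref{T2} confirms the prediction of \cite{SS}.

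In Section \ref{s2} we show that every local limit is a translation invariant Gibbs state with small charge fluctuations. The moment estimate there adapts the method of Bourgade, Mody and Pain \cite{BMP}; see also \cite{BH,BSZ}. The proof of translation invariance is an infinitesimal version of the argument of \cite{FP}, which was used for log-gases in \cite{AS,CL}.

The main step is Section \ref{s3}, which shows that two such states coincide. It follows the energy--entropy argument against domain walls in one dimension \cite{SiSo}, and exchanges pieces of two independent samples as in \cite{She}. A direct exchange costs too much electrostatic energy. The new idea is to exchange the one-sided half derivatives of the two displacement fields. This conserves the quadratic part of the energy and is a triangular change of variables, and away from the ends of the segment it differs from a direct exchange only by a slowly varying displacement. The three theorems are deduced in Section \ref{s4}.

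\section{Local limits arising from the loop equation}\label{s2}

Sums over $i$ run over particles, and sums over $k,l$ over labels. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

\subsection{The loop equation}\label{s21}
We need slightly more generality than in Theorem \ref{T2}. A sequence of ensembles \eqref{ens}, with $N\to\infty$ and with data $V_N,w_{q,N}$, is \emph{admissible} at $E$ if
\begin{itemize}
\item near $E$ we have $V_N\to V$ in $C^2$ and $w_{q,N}\to w_q>0$ in $C^1$;
\item $\mu_N$ converges weakly in probability to a nonrandom probability measure $\mu$ without atoms.
\end{itemize}
The ensembles may be conditioned on the species numbers.

Let $\chi$ be a smooth cutoff with small support, equal to $1$ near $E$. For $\Im\xi>0$ put $v(y)=\chi(y)/(\xi-y)$ and $v_1(y)=(1-\chi(y))/(\xi-y)$. For a probability measure $\nu$ put $m_\nu(\xi)=\int(\xi-y)^{-1}d\nu$. Then
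\begin{equation}\label{Lid}
\mathcal L(\nu,\xi):=\iint\frac{v(y)-v(y')}{y-y'}\,d\nu\,d\nu-2\int vV'd\nu=\big(m_\nu(\xi)-V'(E)\big)^2+h,
\end{equation}
where
\[
h=-V'(E)^2-\iint\frac{v_1(y)-v_1(y')}{y-y'}\,d\nu\,d\nu-2\int\frac{\chi(y)V'(y)-V'(E)}{E-y}\,\frac{E-y}{\xi-y}\,d\nu .
\]
The first factor in the last integral is bounded and continuous. When $\xi\to E$ nontangentially, the second is bounded and tends to $1$ away from $E$. So $h$ stays bounded, and if also $\nu\to\mu$ it tends to a real number $h_0(E)$, which is continuous in $E$. The limit is the same with $V_N$ and $E_N\to E$ in place of $V$ and $E$.

Integration by parts along $v$, with $\xi$ fixed, gives $\E\mathcal L(\mu_N,\xi)\to0$, and so $\mathcal L(\mu,\xi)=0$. Hence $(m_\mu(E+\ii\epsilon)-V'(E))^2\to-h_0(E)$ as $\epsilon\downarrow0$, locally boundedly in $E$. By Stieltjes inversion, $\mu$ has the continuous density $\pi^{-1}\sqrt{\max(h_0,0)}$ near $E$.

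From now on admissibility includes the condition $\rho=\rho(E)>0$. Fix $E_N\to E$, let $X_N$ be the configuration with positions $u_i=N\rho(y_i-E_N)$, and put
\[
s_N(\zeta)=\sum_k\frac1{\zeta-x_k}-\frac{V_N'(E_N)}\rho,\qquad
B_N(\zeta)=\frac\beta2\big(s_N(\zeta)^2+\pi^2\big)+\sum_i\frac{1-\beta q_i^2/2}{(\zeta-u_i)^2}.
\]
We always write $\eta=\Im\zeta$. Let $v_\zeta(u)=\chi(E_N+u/N\rho)/(\zeta-u)$ and $\cD_\zeta=\sum_iv_\zeta(u_i)\partial_{u_i}$. The divergence of this vector field with respect to \eqref{ens} is
\[
\frac{\beta}{2\rho^2}\,\mathcal L\Big(\mu_N,E_N+\frac\zeta{N\rho}\Big)+\sum_i\Big(1-\frac{\beta q_i^2}2\Big)v_\zeta'(u_i)+\frac1{N\rho}\sum_iv_\zeta(u_i)(\log w_{q_i,N})'(y_i),
\]
with $V_N$ in the definition of $\mathcal L$. The last sum, and the effect of $\chi$ on the middle one, are $O(N^{-1}\sum_k|\zeta-x_k|^{-1})$. This tends to $0$ in probability because $\mu$ has no atom at $E$. By \eqref{Lid} we obtain the loop equation
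\begin{equation}\label{loop}
\E[\cD_\zeta G]=-\E\big[(B_N(\zeta)+\epsilon_N)G\big],
\end{equation}
where, for fixed $\zeta$, the error $\epsilon_N$ is uniformly bounded and tends to $0$ in probability.

\begin{proposition}\label{law}
For $\eta\ge1$ and $p\ge1$ we have $\limsup_N\|s_N(\zeta)+\ii\pi\|_p\le C_p/\eta$, where $C_p$ depends only on $p$, $\beta$ and $\Q$.
\end{proposition}

\begin{proof}
Let $\Pi=s_N(\zeta)^2+\pi^2$. Since $\sum_k|\zeta-x_k|^{-2}\le|s_N|/\eta$, the sum in $B_N$ is $O(|s_N|/\eta)$, and both $|\cD_\zeta s_N|$ and $|\cD_\zeta\bar s_N|$ are at most $|s_N|/\eta^2$. Take $G=\Pi^{p-1}\bar\Pi^p$ in \eqref{loop}, with $p$ an integer. For $a=\|\Pi\|_{2p}$ and $b=\|s_N\|_{2p}$, H\"older's inequality gives
\[
a^{2p}\le\big(Cb/\eta+o(1)\big)a^{2p-1}+C(b/\eta)^2a^{2p-2}.
\]
Thus $a\le Cb/\eta+o(1)$. As $b\le\pi+\sqrt a$, we get $\limsup a\le C/\eta$. Finally $\Im s_N<0$, so $|s_N+\ii\pi|\le|\Pi|/\pi$.
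\end{proof}

\subsection{Properties of the limit points}
Let $\gamma_{N,\Lambda}$ be the law of the particles of $X_N$ in $\Lambda$ given the others, computed in the ensemble without conditioning on $\bN$. A \emph{cylinder function} is a function $\exp(-\sum_i\varphi(u_i,q_i))$ with $\varphi\ge0$ of class $C^1$ and of compact support.

\begin{proposition}\label{limits}
For an admissible sequence the laws of $X_N$ are tight. Every limit point $X$ has the following properties.
\begin{enumerate}[\rm(a)]
\item $X$ is tempered. For $s(\zeta)=\lim_n\sum_{|k|\le n}(\zeta-x_k)^{-1}$, $\eta\ge1$ and $a<b$,
\begin{equation}\label{count}
\|s(\zeta)+\ii\pi\|_p\le C_p/\eta,\qquad \|X([a,b))-(b-a)\|_p\le C_p\log(2+b-a).
\end{equation}
\item The law of $X$ is translation invariant.
\item Along a subsequence there is a coupling in which $X_N\to X$ almost surely and, for each $\Lambda$, the total variation distance between $\gamma_{N,\Lambda}(X_N)$ and $\gamma_\Lambda(X)$, as laws of the particles in $\Lambda$, tends to $0$ in probability. Here $\z$ is given by \eqref{fug}.
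\item Along this subsequence $X_N\to X$ in the two senses of Theorem \ref{T2}. If the ensembles are not conditioned, the law of $X$ is a Gibbs state.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $X_N([-R,R])\le(1+R^2)|s_N(\ii)|$. So $(X_N,s_N(\ii))$ is tight, and the charge in a bounded interval has bounded moments. Pass to an almost surely convergent coupling along a subsequence, allowing for the moment that particles of $X$ coincide. The bound
\begin{equation}\label{tail}
\sum_{|x_k|>R}x_k^{-2}\le 2|s_N(\ii R)|/R
\end{equation}
shows that sums of continuous functions that are $O(u^{-2})$ at infinity converge in probability. In particular $s_N(\zeta)\to s(\zeta)$, where for now $s$ is defined by $s(\ii)=\lim s_N(\ii)$ and $s(\zeta)-s(\ii)=\sum_k[(\zeta-x_k)^{-1}-(\ii-x_k)^{-1}]$.

(a) The first bound follows from Proposition \ref{law}. The expansion $\arctan u=\frac\pi2\operatorname{sgn}u-\frac u{1+u^2}+O(\frac1{1+u^2})$ gives
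\[
\pi X([a,b))=-\Im\int_a^bs(u+\ii)\,du+O\big(|s(a+\ii)|+|s(b+\ii)|\big).
\]
Moving the contour to height $1+b-a$ gives the second bound. By the Borel--Cantelli lemma $X$ is tempered. The symmetric sum in (a) therefore converges, and it tends to $-\ii\pi$ as $\zeta\to\ii\infty$. It differs from $s$ by a quantity independent of $\zeta$, which must be zero by the first bound.

(b) Define $B$ and $\cD_\zeta$ for $X$ as above, without a cutoff. By \eqref{tail} and the moment bounds, \eqref{loop} passes to the limit as $\E\cD_\zeta G=-\E[B(\zeta)G]$. This holds when $G$ is a cylinder function, and when $G=\overline{B(\zeta')}$.

By (a), $\|B(\zeta)\|_2\le C/\eta$. So $b_\eta=\ii\eta B(\ii\eta)$ has a weak limit $b$ in $L^2$ along some sequence $\eta\to\infty$. The coefficient $\ii\eta/(\ii\eta-u)$ of $\ii\eta\cD_{\ii\eta}$ is bounded by $1$ and tends to $1$. With $\partial=\sum_i\partial_{u_i}$ it follows that
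\[
\E[\partial G]=-\E[bG].
\]
Now $\partial B=-B'$, so Cauchy's estimate gives $\|\partial b_\eta\|_2\le C/\eta$. Taking $G=\bar b_\eta$ and letting $\eta\to\infty$ along the same sequence gives $\E|b|^2=0$. Thus $\E[\partial G]=0$ for all cylinder functions, and their expectations are unchanged by translations.

(c) By (b) there is almost surely no particle on $\partial\Lambda$, so $X_N(\Lambda)=X(\Lambda)$ eventually. In the variables $u_i$, the powers of $N$ in \eqref{ens} cancel up to a constant, and $\gamma_{N,\Lambda}$ has the form \eqref{kernel}. Its fugacities are $w_{q,N}(y)\rho^{\beta q^2/2-1}$, and its field is
\[
s_N(\ii)-\sum_{x_k\in\Lambda}\frac1{\ii-x_k}+\sum_{x_k\notin\Lambda}\Big(\frac1{u-x_k}-\frac1{\ii-x_k}\Big)+O(1/N).
\]
These converge uniformly on $\Lambda$, in probability, to $z_q(E)$ and $\Phi'_\Lambda(u)$.

(d) Without conditioning, the law of $X_N$ is invariant under $\gamma_{N,\Lambda}$. By (c), the law of $X$ is invariant under $\gamma_\Lambda$, its particles are distinct, and the laws in $\Lambda$ converge in total variation. With conditioning the same argument applies to the two kernels conditioned on the species numbers in $\Lambda$. Convergence in total variation and bounded moments give convergence of the correlation functions in $L^1$.
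\end{proof}

\subsection{The sequence of gaps}
Put $t_k=x_k-x_{k-1}$. A gap is zero exactly when its two labels belong to the same particle, so the gaps also record the charges. For a limit point $X$, which has charge density $1$, define the Palm law by
\[
\E^0G=\E\sum_{k:\,0\le x_k<1}G\big((t_{k+j})_{j\in\mathbb Z}\big).
\]
By standard Palm theory this is a shift invariant probability measure, and it determines the law of $X$. For sequences $x,\tilde x$ that differ at finitely many labels, write
\[
H(\tilde x)-H(x)=-\lim_{n\to\infty}\sum_{-n\le k<l\le n}\big[\log^*(\tilde x_l-\tilde x_k)-\log^*(x_l-x_k)\big],
\]
where $\log^*0=0$ and $\log^*=\log$ otherwise.

\begin{proposition}\label{palm}
For a limit point of unconditioned ensembles, the Palm law has the following properties.
\begin{enumerate}[\rm(P1)]
\item $\|x_r-x_0-r\|_p\le C_p\log(2+|r|)$ for all $p\ge1$.
\item The spectral measure $S$ of $(t_k-1)$ satisfies $S([-\vartheta,\vartheta])\le C\vartheta^2$.
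\item Let $n\ge1$. Condition on $t_0>0$, on $t_n>0$, on the gaps with index outside $[0,n]$, and on $t_0+\dots+t_n$. Then $(t_0,\dots,t_{n-1})$ has density proportional to $e^{-\beta H}\prod z_{q_i}$. The product is over the particles formed by the labels $0,\dots,n-1$. The reference measure sums over the allowed patterns of zero gaps and is Lebesgue measure on the nonzero gaps.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\eta\ge1$ and $0\le u\le1$ we have $|s(\zeta+u)-s(\zeta)|\le2|s(\zeta)|/\eta$. By H\"older's inequality, the first bound of \eqref{count} therefore holds for $s(x_0+\zeta)$ under the Palm law. The second follows as before. If $x_r-x_0>r+\lambda$, then $[x_0,x_0+r+\lambda)$ has charge at most $r+\max\Q$. If $x_r-x_0<r-\lambda$, then $[x_0,x_0+r-\lambda)$ has charge at least $r$. Markov's inequality with high moments now gives (P1).

Put $D_j=x_j-x_0-j$. Then
\[
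s(x_0+\ii\eta)=-\ii\pi\coth\pi\eta+\sum_j\frac{D_j}{(\ii\eta-j)^2}+\sum_j\frac{D_j^2}{(\ii\eta-j)^2(\ii\eta-j-D_j)}.
\]
By (P1) the last sum has $L^2$ norm $O(\eta^{-2}\log^2\eta)$ for large $\eta$. Hence the first has norm $O(1/\eta)$. By Poisson summation, its multiplier as a linear filter of $(t_k-1)$ is
\[
\frac1{1-e^{-\ii\vartheta}}\sum_j\frac{e^{\ii j\vartheta}-1}{(j-\ii\eta)^2}=\frac{-2\pi\vartheta e^{-\eta\vartheta}+O(e^{-\eta})}{1-e^{-\ii\vartheta}}\qquad(0<\vartheta\le1).
\]
Its modulus is bounded below on $[1/\eta,2/\eta]$, so $S([1/\eta,2/\eta])\le C/\eta^2$. The measure $S$ is symmetric, and by (P1) it has no atom at $0$. Summing over dyadic intervals gives (P2).

For (P3), fix $k\ge0$ and use invariance under $\gamma_{[0,R]}$ on the event $x_{k+n+1}<R$. Letting $R\to\infty$ gives the stated conditional law for the labels $k+1,\dots,k+n$ of $X$. Resampling them does not affect the event $0\le x_k<1$. Sum over $k$ and use shift invariance.
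\end{proof}

\section{Exchange of a segment between two gases}\label{s3}

Let $x^+$ and $x^-$ be independent. Assume that their gap sequences are stationary and satisfy (P1)--(P3) with the same $\beta$ and $\z$. We will show that they have the same law. Normalise by $x^\pm_{-1}=0$.

The segment to be exchanged is $I=\{0,\dots,L-1\}$, and all changes will be cut off at a much larger scale $M\ge3L$. Constants in this section do not depend on $L$ or $M$. Put
\[
\br k=1+\min(|k|,|k-L|),\qquad \mathcal C_k=\{t_k^+>0,\ t_k^->0\}.
\]
Let $\hat x^\pm$ be obtained by exchanging $t_k^+$ and $t_k^-$ for $k\in I$, keeping $\hat x^\pm_{-1}=0$. On $\mathcal C_0\cap\mathcal C_L$ this exchanges whole particles, so the product of all the fugacities of the two gases is unchanged.

\subsection{The quadratic part of the energy}
Put $d_k=x_k-k$. For a pair $k<l$ write $r=l-k$, $\Delta=x_l-x_k$ and $D=\Delta-r$. With $J_r=(r^2-\frac14)^{-1}$, the interaction of Kjaer and Hilhorst \cite{KH}, define
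\[
Q=\frac12\sum_{k<l}J_rD^2,\qquad R=\sum_{k<l}R_r(\Delta),\qquad R_r(\Delta)=\log r-\log^*\Delta+\frac Dr-\frac12J_rD^2 .
\]
Only changes in these sums are used. A finite modification does not change the symmetric sum of $D/r$, so it changes $H$ and $Q+R$ by the same amount.

For finitely supported $v$, and with $(\cdot,\cdot)$ the pairing of sequences,
\begin{equation}\label{Qv}
Q(d+v)-Q(d)=(v,Kd)+\tfrac12(v,Kv),\qquad (Kd)_k=\sum_{l\ne k}J_{|l-k|}(d_k-d_l).
\end{equation}
The Fourier series of $|\sin(\vartheta/2)|$ shows that $K$ has symbol $\pi|1-e^{\ii\vartheta}|$.

Let $\nabla v_k=v_k-v_{k-1}$. Let $\nabla^{-1/2}$ and $\nabla^{1/2}$ be convolution with the Taylor coefficients $(a_r)_{r\ge0}$ of $(1-T)^{-1/2}$ and $(b_r)_{r\ge0}$ of $(1-T)^{1/2}$. The $a_r$ are positive and decreasing, and
\[
b=\nabla a,\qquad\sum_rb_r=0,\qquad|\nabla^ma_r|\le C_m(1+r)^{-1/2-m},\qquad K=\pi(\nabla^{1/2})^*\nabla^{1/2}.
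\]
Let $\kappa_k=\kappa(k/M)$, where $\kappa$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
g=x^+-x^-,\qquad \omega=\nabla^{1/2}g,\qquad \psi=\nabla^{-1/2}(\one_I\omega),\qquad \bar x^\pm=x^\pm\mp\kappa\psi .
\]
By (P1) the series for $\omega$ converges absolutely, almost surely. The sequence $\omega$ is stationary, and $\omega_k$ depends only on gaps with index at most $k$. If $\kappa$ were identically $1$, passing from $x^\pm$ to $\bar x^\pm$ would exchange $\nabla^{1/2}d^+$ and $\nabla^{1/2}d^-$ on $I$.

\begin{proposition}\label{quad}
Let $\Delta_Q$ be the change in $Q(d^+)+Q(d^-)$ when $x^\pm$ is replaced by $\bar x^\pm$. For fixed $L$, $\Delta_Q\to0$ in probability as $M\to\infty$.
\end{proposition}

\begin{proof}
By \eqref{Qv}, $\Delta_Q=(\kappa\psi,K\kappa\psi)-(\kappa\psi,Kg)$. Here $\kappa\psi=\sum_{j\in I}\omega_j\phi^j$, with $\phi^j_k=\kappa_ka_{k-j}\one_{k\ge j}$. The coefficients of $\sum_{r\ge0}\kappa_{j+r}a_re^{\ii r\vartheta}$ decrease and are $O((1+r)^{-1/2})$. So this sum is $O(|\vartheta|^{-1/2})$ uniformly in $M$, and it tends to $(1-e^{\ii\vartheta})^{-1/2}$ for $\vartheta\ne0$.

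Dominated convergence for Lebesgue measure gives $(\phi^j,K\phi^{j'})\to\pi\delta_{jj'}$. Dominated convergence for the spectral measure $2\,dS/|1-e^{\ii\vartheta}|$ of $\omega$, which has no atom at $0$, gives $(\phi^j,Kg)\to\pi\omega_j$ in $L^2$. Both terms of $\Delta_Q$ therefore tend to $\pi\sum_{j\in I}\omega_j^2$.
\end{proof}

We next compare $\bar x^\pm$ with the direct exchange. By the definitions,
\[
\bar x^\pm=\hat x^\pm\pm\Theta,\qquad \Theta_k=\sum_{j\le k}\theta_j,\qquad\theta=\one_I\nabla g-\nabla(\kappa\psi).
\]
Put $r_k=k+1$ for $k\in I$, and $r_k=k-L+1$ for $k\ge L$.

\begin{proposition}\label{theta}
The sequence $\theta$ vanishes outside $[0,2M]$, and $\theta_k$ is a linear function of the gaps with index strictly less than $k$. Moreover
\begin{gather}
\|\theta_k\|_2\le Cr_k^{-1}\min\big(1,\sqrt{L/r_k}\big),\qquad \|\nabla\theta_k\|_2\le Cr_k^{-2}\quad(k\ne0,L),\label{th1}\\
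\Big\|\sum_{k\in I}\theta_k\Big\|_2+\Big\|\sum_{k\ge L}\theta_k\Big\|_2\le C\sqrt{\log L},\label{th2}
\end{gather}
where the restriction $k\ne0,L$ applies only to the second bound in \eqref{th1}.
\end{proposition}

\begin{proof}
Since $\nabla g=\nabla^{1/2}\omega$ and $\nabla\psi=\nabla^{1/2}(\one_I\omega)$,
\[
\theta_k=\sum_{j<0}b_{k-j}\omega_j\quad(k\in I),\qquad \theta_k=-\nabla(\kappa\psi)_k\quad(k\ge L).
\]
This proves the first sentence. By (P2), a sum of $n$ consecutive terms of $\omega$ has second moment at most $C\int\min(n^2,\vartheta^{-2})|\vartheta|^{-1}dS\le Cn$. Summation by parts from $j=-1$ gives, for $k\in I$,
\[
\|\theta_k\|_2\le C\sum_{n\ge1}(r_k+n)^{-5/2}\sqrt n\le C/r_k,
\]
and one more difference gains a factor $1/r_k$. For $k\ge L$, summation by parts from $j=L-1$ in $\psi_k=\sum_{j\in I}a_{k-j}\omega_j$ gives
\[
\|\nabla^m\psi_k\|_2\le C\sum_{n\le L}(r_k+n)^{-3/2-m}\sqrt n+C(r_k+L)^{-1/2-m}\sqrt L .
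\]
This is at most $Cr_k^{-m}\min(1,\sqrt{L/r_k})$ for $m=1,2$, and also for $m=0$ when $k\ge M$. This proves \eqref{th1}.

The sums in \eqref{th2} equal $g_{L-1}-\psi_{L-1}$ and $\psi_{L-1}$. As filters of $\nabla g$, both $g_{L-1}$ and $\psi_{L-1}$ have squared multipliers at most $C\min(L/|\vartheta|,\vartheta^{-2})$. By (P2) the integral of this against $S$ is $O(\log L)$.
\end{proof}

\subsection{The exchange map}
The sequences $\bar x^\pm$ need not be configurations, since adding $\Theta$ can split particles and reverse their order. We therefore apply each increment $\theta_j$ gradually, a little to the right of $\hat x^\pm_j$.

Let $\Psi$ be smooth, equal to $0$ on $(-\infty,\ell]$ and to $1$ on $[2\ell,\infty)$, with $0\le\Psi'\le2/\ell$. For $\sigma=\pm$ define the \emph{exchange map} by
\begin{equation}\label{map}
\tilde x^\sigma_k=\hat x^\sigma_k+\sigma f^\sigma(\hat x^\sigma_k),\qquad f^\sigma(u)=\sum_j\theta_j\Psi(u-\hat x^\sigma_j).
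\end{equation}

\begin{proposition}\label{swap}
Let $\epsilon>0$. There are $\ell$ and $C$ such that, for all large $L$ and a suitable $M$, there is an event $\mathcal G$ of probability at least $1-\epsilon$ with the following properties.
\begin{enumerate}[\rm(a)]
\item On $\mathcal G$ we have $|\tilde t^\pm_k-\hat t^\pm_k|\le C\br k^{-3/4}$ for all $k$.
\item The image under \eqref{map} of any event $\mathcal A\subset\mathcal G\cap\mathcal C_0\cap\mathcal C_L$ has probability at least $L^{-\epsilon}\,\PP(\mathcal A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: pointwise bounds.} Fix $\delta=1/20$. Let $\mathcal G_0$ be the event that, for all $k,l$,
\begin{equation}\label{good}
|x^\pm_l-x^\pm_k-(l-k)|\le A(\br k+|l-k|)^\delta,\qquad|\theta_k|\le A\br k^{\delta-1}.
\end{equation}
We can choose $A$, independently of $L$ and $M$, so that $\PP(\mathcal G_0)\ge1-\epsilon/2$. For the first condition this is a union bound using (P1). For the second, \eqref{th1} shows that the maximum of $|\theta_k|$ over $2^n\le r_k<2^{n+1}$ has $L^2$ norm $O(2^{-n})$.

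We work on $\mathcal G_0$. The first bound in \eqref{good} also holds for $\hat x^\sigma$, with a larger constant, because each of its increments is a sum of at most three increments of $x^\pm$. Hence $|\hat x^\sigma_j-\hat x^\sigma_k|\le2\ell$ implies $|j-k|\le4\ell+C_A\br k^\delta$. Treating $\br k^\delta\le\ell$ and $\br k^\delta>\ell$ separately, we find for large $\ell$ that
\begin{equation}\label{half}
\sup_u\sum_j|\theta_j|\,\Psi'(u-\hat x^\sigma_j)\le C_A\ell^{\delta-1}\le\tfrac12 .
\end{equation}
Fix such an $\ell$. Constants may now depend on $A$ and $\ell$. Put
\[
e^\sigma_k=\sum_{j\le k}\theta_j\big(1-\Psi(\hat x^\sigma_k-\hat x^\sigma_j)\big),\qquad\text{so that}\qquad\tilde x^\sigma=\bar x^\sigma-\sigma e^\sigma .
\]
The same count of labels gives
\begin{equation}\label{small}
|e^\sigma_k|+\sup_{[\hat x^\sigma_{k-1},\hat x^\sigma_k]}|(f^\sigma)'|\le C\br k^{2\delta-1}.
\end{equation}
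Since $\hat t^\sigma_k\le C\br k^\delta$, this proves (a). For large $M$ we also have $\tilde x_k^\sigma=x_k^\sigma$ unless $0\le k<3M$.

\smallskip
\emph{Step 2: change of variables.} By \eqref{half}, $\frac12\hat t^\sigma_k\le\tilde t^\sigma_k\le\frac32\hat t^\sigma_k$. So $\tilde x^\sigma$ has the same pattern of zero gaps as $\hat x^\sigma$.

Suppose that the gaps of both gases with index less than $k$ are known. Then so are $\theta_j$ and $\hat x^\sigma_j$ for $j<k$. Moreover $\tilde x^\sigma_k$ is the value at $\hat x_k^\sigma$ of the function $u+\sigma\sum_{j<k}\theta_j\Psi(u-\hat x^\sigma_j)$, which is strictly increasing. By induction the exchange map is injective on $\mathcal G_0$. Up to a permutation of the nonzero gaps, its Jacobian matrix is triangular.

Apply (P3) to each gas, taking for $n$ the first index beyond $3M$ with a nonzero gap. On $\mathcal G_0\cap\mathcal C_0\cap\mathcal C_L$ the map preserves these indices, the conditioning, and the product of the fugacities. The image of an event $\mathcal A$ contained in this set thus has probability $\E[\one_{\mathcal A}W]$, where
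\[
\log W=\sum_{\sigma=\pm}\Big\{\sum_{k:\,\hat t^\sigma_k>0}\log\big(1+\sigma(f^\sigma)'(\hat x^\sigma_k)\big)-\beta\big[H(\tilde x^\sigma)-H(x^\sigma)\big]\Big\}.
\]
It remains to show that $\one_{\mathcal G_0}\log W=o(\log L)$ in probability, when $M$ grows fast enough with $L$.

\smallskip
\emph{Step 3: linearisation.} By \eqref{small}, replacing each logarithm in the Jacobian by $\sigma(f^\sigma)'(\hat x_k^\sigma)$ causes a total error $O(1)$.

Consider next $Q$. We have $|\Theta_{k\pm r}-\Theta_k|\le Cr^\delta$ for all $r\geq1$, and $|\Theta_{k\pm r}-\Theta_k|\le Cr\br k^{\delta-1}$ for $r\le\br k/2$. Hence $|(K\Theta)_k|\le C\br k^{2\delta-1}$. As $K$ is bounded on square summable sequences, \eqref{Qv} and \eqref{small} show that the total change in $Q$ is
\[
\Delta_Q-\sum_\sigma\sigma\,(e^\sigma,K\hat d^\sigma)+O(1).
\]

For $R$, call a pair $k<l$ \emph{short} if $r\le\br k/2$ and \emph{long} otherwise. There are $O(r)$ long pairs with a given $r$. For them $|D|\le Cr^\delta$, both before and after the map, so $R_r=O(r^{3\delta-3})$ once $r$ exceeds a constant. These pairs contribute $O(1)$. The remaining long pairs are bounded in number and lie near $0$ or $L$. Their contribution is bounded in probability, by stationarity and the bounds on $\tilde t/\hat t$.

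For a short pair, the gaps involved lie all inside or all outside $I$. The direct exchange then only permutes the two values of $\Delta$, and it suffices to compare $\tilde x^\sigma$ with $\hat x^\sigma$. Pairs with $\Delta=0$ do not change. For the others, $\Delta=\hat x^\sigma_l-\hat x^\sigma_k$ is multiplied by $1+\alpha$, where
\[
\alpha=\sigma\,\frac{f^\sigma(\hat x^\sigma_l)-f^\sigma(\hat x^\sigma_k)}{\Delta},\qquad|\alpha|\le\min\big(\tfrac12,C\br k^{2\delta-1}\big).
\]
A direct calculation gives
\[
R_r((1+\alpha)\Delta)-R_r(\Delta)=-\alpha J_rD\Big(D+\frac1{4r}\Big)+\frac{\alpha^2}2(1-J_r\Delta^2)+O(|\alpha|^3).
\]
Since $|1-J_r\Delta^2|\le C(1+D^2)/r$, the last two terms, summed over all short pairs, are at most $C\sum_k\br k^{6\delta-2}(1+\log\br k)=O(1)$.

We collect the terms that are linear in $\theta$. For a sequence $x$ define
\begin{align*}
Y_j(x)={}&\sum_{k:\,t_k>0}\Psi'(x_k-x_j)+\beta\sum_{k\ge j}\big(1-\Psi(x_k-x_j)\big)(Kd)_k\\
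&+\beta\sum_{k<l,\ \Delta>0}J_rD\Big(D+\frac1{4r}\Big)\frac{\Psi(x_l-x_j)-\Psi(x_k-x_j)}{\Delta}.
\end{align*}
Let $\hat Y^\sigma_j$ be $Y_j(\hat x^\sigma)$ with the last sum restricted to short pairs. We have shown that
\begin{equation}\label{lin}
\log W=\sum_j\theta_j(\hat Y_j^+-\hat Y_j^-)-\beta\Delta_Q+O_\PP(1),
\end{equation}
where $O_\PP(1)$ is bounded in probability on $\mathcal G_0$, uniformly in $L$ and $M$.

\smallskip
\emph{Step 4: reduction to a stationary sequence.} Let $n$ be the number of labels with positions in $[x_j,x_j+2\ell]$. The first two sums in $Y_j$ have at most $n$ nonzero terms. In the third, only pairs with $k\le j+n$ and $l>j$ contribute. There are at most $r+n$ such pairs with a given $r$. Each contributes $O((1+|D|)^3r^{-3})$, because the last quotient is $O(1/(1+\Delta))$ and $1+r\le(1+\Delta)(1+|D|)$.

This has two consequences. First, $|Y_j(x^\pm)|$ is bounded by a polynomial in
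\[
\sup_{k<l}|D|\,(1+|k-j|+|l-j|)^{-\delta},
\]
which has all moments by (P1). So $Z_j=Y_j(x^+)-Y_j(x^-)$ is a stationary sequence in $L^2$. It does not depend on $L$ or $M$.

Second, on $\mathcal G_0$ we have $n\le C\br j^\delta$. Expand $Kd$ by \eqref{Qv}. The terms of $\hat Y^\sigma_j$ or $Y_j(x^\pm)$ that involve a label further than $\br j/10$ from $j$ then add up to $O(\br j^{3\delta-1})$. The other terms of $\hat Y_j^\sigma$ agree with those of $Y_j(x^{-\sigma})$ if $j\in I$, and with those of $Y_j(x^\sigma)$ if $j\ge L$. Since $\sum_j\br j^{4\delta-2}=O(1)$, \eqref{lin} becomes
\begin{equation}\label{lin2}
\log W=-\sum_{j\in I}\theta_jZ_j+\sum_{j\ge L}\theta_jZ_j-\beta\Delta_Q+O_\PP(1).
\end{equation}

\smallskip
\emph{Step 5: averaging.} Write $Z_j=\bar Z+Z_j^0$, where $\bar Z$ is the conditional expectation given the shift invariant events. By \eqref{th2}, the contribution of $\bar Z$ to \eqref{lin2} has $L^1$ norm $O(\sqrt{\log L})$.

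By the mean ergodic theorem, a sum of $r$ consecutive terms of $Z^0$ has $L^2$ norm $r\epsilon_r$, where $\epsilon_r\to0$. Summation by parts, the Cauchy--Schwarz inequality and \eqref{th1} give
\[
\E\Big|\sum_{0\le j<L}\theta_jZ^0_j\Big|+\E\Big|\sum_{L\le j<2L}\theta_jZ^0_j\Big|\le C\epsilon_L+C\sum_{r<L}\frac{\epsilon_r}r=o(\log L).
\]
The terms with $j\ge2L$ contribute $O(1)$ in $L^1$, again by \eqref{th1}. Finally, by Proposition \ref{quad} we can choose $M$ so large that $\PP(|\Delta_Q|>1)\le1/L$. For large $L$ the event $\mathcal G=\mathcal G_0\cap\{W\ge L^{-\epsilon}\}$ has the required properties.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{uniq}
For given $\beta$ and $\z$, at most one stationary law satisfies {\rm(P1)--(P3)}.
\end{proposition}

\begin{proof}
Otherwise take $x^\pm$ with different laws. There is a bounded Lipschitz function $\varphi$ of finitely many gaps with $\E\varphi(x^+)>\E\varphi(x^-)$. Let $\varphi_k$ be its shifts and $\bar\varphi^\pm$ their ergodic averages in the two gases. Put $U_k=\varphi_k(x^+)-\varphi_k(x^-)$. Let $\mathcal T$ be the event that
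\[
\sum_{-r\le k<0}U_k>0>\sum_{0\le k<r}U_k\qquad\text{for all integers } r\in[\sqrt L,L].
\]
For such an $r$, the event $\mathcal T$ and its shift by $r$ prescribe opposite signs for the same sum, so they are disjoint. The shifts of $\mathcal T$ by the multiples of $\lceil\sqrt L\rceil$ in $[0,L]$ are thus pairwise disjoint. By stationarity,
\begin{equation}\label{upper}
\PP(\mathcal T)\le2L^{-1/2}.
\end{equation}

On the other hand, choose $c^+>c^-$ such that the events $\{\bar\varphi^+>c^+\}$ and $\{\bar\varphi^-<c^-\}$ have positive probability. They are shift invariant, and among any $\max\Q$ consecutive gaps one is nonzero. By independence, their intersection with $\mathcal C_0$ is an event $F$ of probability $p>0$. By the mean ergodic theorem the Ces\`aro limit of $\PP(F\cap\mathcal C_L)$ is at least $p^2$. So $\PP(F\cap\mathcal C_L)\ge p^2/2$ for infinitely many $L$.

Apply Proposition \ref{swap} with $\epsilon=p^2/8$. By part (a), on $\mathcal G$ the exchange map preserves $\sum_{-r\le k<0}U_k$ and reverses the sign of $\sum_{0\le k<r}U_k$, up to errors $O(r^{1/4})$, for all $r\le L$. On $F$, both sums divided by $r$ tend almost surely to a limit greater than $c^+-c^-$. So all of $F\cap\mathcal C_L\cap\mathcal G$, apart from a set of probability $o(1)$, is mapped into $\mathcal T$. By part (b), $\PP(\mathcal T)\ge\frac14p^2L^{-1/8}$ for infinitely many $L$. This contradicts \eqref{upper}.
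\end{proof}

\section{The grand canonical and canonical ensembles}\label{s4}

\subsection{Grand canonical case}
Every $\z$ has the form \eqref{fug}, for example with a quadratic $V$ and constant $w_q$. Propositions \ref{limits}, \ref{palm} and \ref{uniq} therefore give the following statement, which contains Theorem \ref{T2}.

\begin{proposition}\label{conv}
For each $\z$ there is a translation invariant Gibbs state $\cS_{\beta,\z}$ with the following property. For every unconditioned admissible sequence with $\z(E)=\z$, and all $E_N\to E$, the configuration $X_N$ converges to $\cS_{\beta,\z}$ in the senses of Theorem \ref{T2}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $X$ be a sample from any Gibbs state, let $\Lambda=[-R,R]$, and put $N=X(\Lambda)$, so that $N/2R\to1$. In the variable $y=u/R$, the law $\gamma_\Lambda(X)$ is an ensemble \eqref{ens} on $(-1,1)$ with
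\[
w_{q,N}=(R/N)^{1-\beta q^2/2}z_q,\qquad V_N'(y)=-\frac RN\,\Phi'_\Lambda(Ry).
\]
As $X$ is tempered, $V_N'(y)\to-\frac12\,\mathrm{p.v.}\!\int_{|u|>1}(y-u)^{-1}du$, locally uniformly in the complex unit disc.

The charge distribution of $X$ in $\Lambda$, rescaled, tends almost surely to the uniform law on $(-1,1)$. Since the state is invariant under $\gamma_\Lambda$, there is a sequence $R\to\infty$ along which, for almost every $X$, the same convergence holds in probability under $\gamma_\Lambda(X)$. These ensembles are then admissible at $0$, with $\rho=\frac12$, and \eqref{fug} equals $\z$. By Proposition \ref{conv}, $\gamma_\Lambda(X)$ converges weakly to $\cS_{\beta,\z}$ for almost every $X$. Averaging over $X$ shows that the state is $\cS_{\beta,\z}$.

Conditioning on a tail event of positive probability gives another Gibbs state, so uniqueness implies tail triviality. In particular $\cS_{\beta,\z}$ is ergodic.

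For continuity, let $\z_j\to\z$. With a fixed quadratic $V$ and constant weights, choose $N_j\to\infty$ so fast that the $j$th ensemble is within $1/j$ of $\cS_{\beta,\z_j}$ in a metric for weak convergence. By Appendix \ref{app} this sequence is admissible, so it converges to $\cS_{\beta,\z}$.
\end{proof}

\subsection{Canonical case}
We first find the multipliers. We then use a distant part of the gas as a reservoir of particles, in the spirit of \cite{Ge}.

\begin{proposition}\label{mult}
The limit $P(\lambda)=\lim N^{-1}\log\E e^{\lambda\cdot\bN}$ exists and is of class $C^1$, and its gradient is the left side of \eqref{lam}. Equation \eqref{lam} has a solution.
\end{proposition}

\begin{proof}
By Proposition \ref{conv}, the mean number of particles of charge $q$ in $[E,E+1/N]$ tends to $\rho(E)\varrho_q(\z(E))$. The convergence is uniform on compact subsets of the bulk, since $E_N\to E$ is allowed there. The bulk has full $\mu$-measure, so $\E N_q/N\to\int\varrho_q(\z(E))\,d\mu$. Applying this to the weights $e^{\lambda_q}w_q$ and integrating in $\lambda$ proves the first statement.

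We claim that $\varrho_q(\z)\to0$ whenever $z_q^{q'}/z_{q'}^{q}\to0$ for some $q'\in\Q$. Fix an interval $\Lambda$. The constants in \eqref{count} do not depend on $\z$, and the probability of a particle within $\epsilon$ of $\partial\Lambda$ is at most $4\epsilon$. So $X(\Lambda)$ and $\sup_\Lambda|\Phi'_\Lambda|$ are tight, uniformly in $\z$. When these are bounded, the $\gamma_\Lambda$-probability of species numbers $\ba$ is proportional to $\prod z_q^{a_q}$ up to bounded factors. Replacing $q'$ particles of charge $q$ by $q$ particles of charge $q'$ multiplies this product by a factor that tends to infinity. Hence $\PP(a_q\ge q')\to0$, and $\limsup\varrho_q\le q'/|\Lambda|$. This proves the claim.

Since $\sum_qq\varrho_q=\sum_qqc_q=1$, the claim shows that for $\lambda$ not proportional to $(q)_{q\in\Q}$,
\[
\lim_{t\to\infty}\lambda\cdot\operatorname{grad}P(t\lambda)=\max_q\lambda_q/q>\sum_q\lambda_qc_q .
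\]
Thus the convex function $P(\lambda)-\sum\lambda_qc_q$ tends to infinity along every such ray, and it is constant in the direction $(q)_{q\in\Q}$. It therefore attains its minimum.
\end{proof}

Fix a solution $\lambda$ and replace $w_q$ by $e^{\lambda_q}w_q$. This does not change the conditioned ensemble. By Proposition \ref{mult} and Chernoff's bound, we now have $\bN/N\to(c_q)$ in probability. Call a sequence $\bn$ of species numbers, defined for infinitely many $N$, \emph{typical} if $\PP(\bN=\bn)=e^{-o(N)}$. Let $X_N^{E'}$ be the configuration $(N(y_i-E'),q_i)_i$.

\begin{proposition}\label{avg}
Condition on a typical sequence, and let $E'$ be independent and uniform on a compact interval in the bulk. Then $(E',X_N^{E'})$ converges in law. Given $E'$, the limit is $\cS_{\beta,\z(E')}$ dilated by $1/\rho(E')$.
\end{proposition}

\begin{proof}
Let $\bar G=\int f(E')G(X_N^{E'})\,dE'$, where $G$ is a cylinder function and $f\in C^1$ has compact support in the bulk. Multiply the unconditioned ensemble by $e^{\tau_NN\bar G}$, where $\tau_N\to0$. We check that Proposition \ref{conv} still holds.

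The factor is $e^{o(N)}$, so $\mu_N\to\mu$ by Appendix \ref{app}. Resampling a microscopic interval changes $N\bar G$ by $O(1)$, so Proposition \ref{limits}(c) is unaffected. The loop equation \eqref{loop} gains the term $\tau_N\cD_\zeta(N\bar G)$. In $\cD_\zeta(N\bar G)$, replace the value of the vector field at $y_i$ by its value at $E'$. The error is at most $C\sum_i\sup_{|u-u_i|\le C}|v'_\zeta(u)|$. What remains involves only the derivative of $G(X_N^{E'})$ in $E'$, and after integration by parts it is bounded by $C\int|v_\zeta'|\,du+C\sup|v_\zeta|$. For fixed $\zeta$ the new term is therefore $O(\tau_N(1+|s_N(\zeta)|))$. It is absorbed in the proof of Proposition \ref{law}, and it vanishes in the limit.

Hence the mean of $\bar G$ in the modified ensemble has the same limit $\bar g$ as in the original one. By Jensen's inequality and the convexity of $\tau\mapsto\log\E e^{\tau N\bar G}$, for $\tau_N>0$,
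\[
\E[\bar G\mid\bN=\bn]\le\frac{\log\E e^{\tau_NN\bar G}-\log\PP(\bN=\bn)}{\tau_NN}\le\bar g+o(1)-\frac{\log\PP(\bN=\bn)}{\tau_NN}.
\]
Let $\tau_N\to0$ slowly, and repeat the argument with $-f$. This gives $\E[\bar G\mid\bN=\bn]\to\bar g$, which proves the proposition.
\end{proof}

Consider a window $\Lambda$ and species numbers $\ba,\bb$ of equal total charge. Let $\pi_\bb$ be the probability in the unconditioned ensemble, given the particles outside $\Lambda$, that the numbers in $\Lambda$ are $\bb$. Let $\one_\ba$ indicate that they are $\ba$. For every bounded function $G$ of the particles outside $\Lambda$,
\begin{equation}\label{balance}
\E\big[G\,\one_\ba\pi_\bb;\ \bN=\bn\big]=\E\big[G\,\one_\bb\pi_\ba;\ \bN=\bn+\bb-\ba\big].
\end{equation}
Indeed, both sides equal the integral of $G\pi_\ba\pi_\bb$ over the event that the numbers outside $\Lambda$ are $\bn-\ba$. Let $\mathbb L=\{\be\in\mathbb Z^\Q:\sum_qqe_q=0\}$.

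\begin{proposition}\label{shift}
Let $\bn$ be typical and $\be\in\mathbb L$. Then $\PP(\bN=\bn+\be)/\PP(\bN=\bn)\to1$. Along any subsequence, the two conditioned ensembles have the same local limits at each point $E$ of the bulk.
\end{proposition}

\begin{proof}
Write $\be=\bb-\ba$ with $\ba,\bb\ge0$. Take a compact interval in the bulk that does not contain $E$. Let $F$ and $F'$ be the averages of $\one_\ba\pi_\bb$ and $\one_\bb\pi_\ba$ over the windows $[E',E'+1/N]$, with $E'$ in this interval.

Under any typical conditioning, $F$ and $F'$ tend in probability to the same constant $c$. To see this, note that the estimates of Section \ref{s2} are uniform in $E'$. So Proposition \ref{limits}(c) applies to the limit in Proposition \ref{avg}, and $\pi_\ba,\pi_\bb$ converge jointly with the configuration. Now average first over blocks of length $R/N$, let $N\to\infty$, and then let $R\to\infty$. By ergodicity, both block averages tend to the expectation of $\pi_\ba\pi_\bb$ in the limit state at $E'$. The constant $c$ is its average over $E'$.

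Every large integer is a sum of elements of $\Q$. Applying \eqref{kernel} in a large interval therefore shows that a window has species numbers $\ba$ with positive probability. Hence $c>0$.

Averaging \eqref{balance} gives $\E[GF;\bN=\bn]=\E[GF';\bN=\bn+\be]$ for functions $G$ of the particles near $E$. With $G=1$ and $F'\le1$, this shows that $\bn+\be$ is typical. We may then replace both $F$ and $F'$ by $c$, which proves both statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We first show that $\bn_N$ is typical. Since $\bN/N\to(c_q)$ in probability and $\bN$ takes polynomially many values, some $\bn_N^*=\bn_N+o(N)$ has probability at least $N^{-C}$. Join $\bn_N^*$ to $\bn_N$ by $o(N)$ steps from a finite symmetric generating set of $\mathbb L$. Suppose that, for infinitely many $N$, some step reduces the probability by a factor greater than $2$. The starting points of the first such steps form a typical sequence, which contradicts Proposition \ref{shift}. Hence $\PP(\bN=\bn_N)\ge N^{-C}2^{-o(N)}$.

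Let $X$ be a local limit at $E$ of the conditioned ensembles. By the proof of Proposition \ref{limits}(d), its law is invariant under $\gamma_\Lambda$ conditioned on the species numbers in $\Lambda$. Apply \eqref{balance} to the microscopic window $\Lambda$ at $E$. By Propositions \ref{shift} and \ref{limits}(c), the limit satisfies
\[
\E[G\one_\ba\pi_\bb]=\E[G\one_\bb\pi_\ba],
\]
where $G$ is any cylinder function supported outside $\bar\Lambda$, and $\pi$ is now computed from $\gamma_\Lambda$. Summing over $\bb$ shows that $\pi_\ba$ is the conditional probability of $\ba$, given $X(\Lambda)$ and the particles outside $\Lambda$. So the law of $X$ is a Gibbs state. Theorem \ref{T1} identifies it, and Proposition \ref{limits}(d) gives the modes of convergence.
\end{proof}

\section{Concluding remarks}
We have shown that the bulk of a log-gas with commensurate positive charges is described, at every temperature, by one family of point processes. The potential enters only through the local scale and the fugacities \eqref{fug}. Since the circle is among the allowed ensembles, the limit can be identified whenever the circular gas has been solved. Table \ref{tab} lists these cases. In the second of them, \cite{SS} gives $\varrho_1=2r\arctan(1/2r)$.

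\begin{table}[htbp]
\caption{Cases in which $\cS_{\beta,\z}$ is a known process}\label{tab}
\begin{tabular}{ccl}\hline\hline
Charges & $\beta$ & Bulk limit\\ \hline
$\{1\}$ & any & $\mathrm{Sine}_\beta$ with unit density \cite{KS,VV}\\
$\{1,2\}$ & $1$ & the Pfaffian process of \cite{Fo10,SS}, with $r=z_1/(2\pi\sqrt{z_2})$\\
\hline\hline
\end{tabular}
\end{table}

The following questions are not settled by our argument.
\begin{enumerate}
\item The exchange needs segments of exactly equal charge. Do the theorems hold for charges with irrational ratios?
\item The ergodic theorem gives no rate of convergence, and we obtain only one derivative of the pressure. Is $\cS_{\beta,\z}$ analytic in $\z$, and how fast do its correlations decay?
\item The plasma interpolating between $\beta=2$ and $\beta=4$, raised in \cite{FL}, has exponents that are not of the form $\beta q_iq_j$. Each species then has its own displacement field, and a different exchange map would be needed.
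\end{enumerate}

\appendix
\section{Convergence of the charge distribution}\label{app}
We adapt the standard argument of \cite{BG}. Put $k(y,y')=V(y)+V(y')-\log|y-y'|$ and $\mathcal I(\nu)=\iint k\,d\nu\,d\nu$. Under stereographic projection, $k$ is the logarithmic kernel of the circle plus one-body terms that are bounded below. It therefore extends to a lower semicontinuous kernel, bounded below, on the closure of $\Sigma$ in the circle. The functional $\mathcal I$ has a unique minimiser $\mu$, the equilibrium measure. It has no atoms, and so it is carried by $\Sigma$.

For fixed species numbers, \eqref{ens} is proportional to
\[
\exp\Big(-\frac\beta2\sum_{i\ne j}q_iq_jk(y_i,y_j)\Big)\prod_iw_{q_i}(y_i)e^{-\beta q_i^2V(y_i)}\,dy_i,
\]
where we now integrate over unordered positions. The product measure has mass $e^{O(N)}$. For every $A>0$,
\[
\sum_{i\ne j}q_iq_jk(y_i,y_j)\ge N^2\iint\min(k,A)\,d\mu_N\,d\mu_N-CAN .
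\]
In the other direction, let $\nu$ have bounded density and compact support in $\Sigma$. Jensen's inequality, with independent positions of law $\nu$, bounds the partition function below by $\exp(-\frac\beta2N^2\mathcal I(\nu)-O(N))$. Restricting and mollifying $\mu$ gives such $\nu$ with $\mathcal I(\nu)$ arbitrarily close to $\mathcal I(\mu)$.

By compactness, on the complement of an open neighbourhood of $\mu$ the truncated energy exceeds $\mathcal I(\mu)$ by a positive constant once $A$ is large. Hence $\mu_N$ lies outside that neighbourhood with probability at most $e^{-cN^2}$ for large $N$. This bound is uniform in the species numbers, so it holds with or without conditioning on them.

\end{document}
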